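\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\al}{\alpha}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notational conventions}
\numberwithin{equation}{section}

\begin{document}

\title[Haagerup's relations in stably finite $C^*$-algebras]{The exact range of Haagerup's relations in stably finite $C^*$-algebras}
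\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for which $n\geq 2$ and $\delta<1$ the relations $\sum_{i=1}^n x_i^*x_i=1$, $\sum_{i=1}^n x_ix_i^*\leq\delta$, which exclude tracial states, can be satisfied in a stably finite $C^*$-algebra: this is possible if and only if $\delta\geq 1/(n-1)$. This is the sharp form of the recent negative solution of Kaplansky's quasitrace problem, obtained for $n=24$, $\delta=2/3$ and then for $n=8$, $\delta>1/2$. We also compute, for all $n$ and $\delta$, the best bound that the corresponding relation between two projections imposes on their quasitraces. The proofs rest on a Borsuk--Ulam theorem for a compact manifold of matrix tuples.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Quasitraces are the functionals that govern comparison of projections in a $C^*$-algebra. Every stably finite unital $C^*$-algebra has one \cite{han}, \cite{bh}, and every state on the $K_0$-group of a unital $C^*$-algebra comes from one \cite{br92}. Whether they are always linear is known as Kaplansky's problem. Haagerup \cite{haa} proved that they are linear on exact $C^*$-algebras. On the way he showed that a unital $C^*$-algebra has no tracial state if and only if, for some $n\geq2$ and $\delta<1$, it contains elements $x_1,\dots,x_n$ such that
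\begin{equation}\label{haagerup relations}
\sum_{i=1}^n x_i^*x_i=1,\qquad \sum_{i=1}^n x_ix_i^*\leq \delta\cdot 1 .
\end{equation}
Following Blackadar and R{\o}rdam \cite{br26} we call such a tuple \emph{$(n,\delta)$-hyponormal}, and we write $\B(n,\delta)$ for the universal unital $C^*$-algebra generated by one. The relations force $\delta\geq 1/n$, and for $\delta=1/n$ they say that the $\sqrt n\,x_i$ are isometries with orthogonal ranges.

In 2026 Kaplansky's problem was solved in the negative by OpenAI \cite{oai}, who showed that $\B(24,2/3)$ has a quasitrace. The proof was reworked in \cite{br26}. There the set of pairs $(n,\delta)$ for which $\B(n,\delta)$ has a quasitrace is singled out for study, and it is shown to contain $(8,\delta)$ for $\delta>1/2$, see \cite[Thm. 2.1, Prop. 2.2]{br26}. By multiplying generators one then reaches values of $\delta$ of order $n^{-1/3}$, which is far from the trivial bound $1/n$. In this article we determine the set completely. We prove, see Theorem \ref{main theorem}, that for $1/n\leq\delta<1$
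$$
\B(n,\delta)\ \text{has a quasitrace}\quad\Longleftrightarrow\quad \delta\geq\frac1{n-1}.
$$
So stable finiteness improves the trivial bound by exactly one generator. The shortest tuples that can occur have length three, and there is an $AW^*$-factor of type $\mathrm{II}_1$ in which
$$
x_1^*x_1+x_2^*x_2+x_3^*x_3=1,\qquad x_1x_1^*+x_2x_2^*+x_3x_3^*=\tfrac12 .
$$
The necessity of the bound is elementary and we claim no novelty for it. The substance lies in the sufficiency.

The threshold $1/(n-1)$ is explained by a more general statement. Suppose that $\sum x_i^*x_i=p$ and $\sum x_ix_i^*\leq\delta q$ for two projections $p$, $q$. Every trace then satisfies $\tau(p)\leq\delta\,\tau(q)$. We show that, as long as $\delta+1/\delta\leq n$, every quasitrace satisfies
$$
\tau(p)\leq\Big(n-\frac1\delta\Big)\tau(q),
$$
and that equality occurs (Theorem \ref{sharp inequality}). The constant equals $1$ precisely when $\delta=1/(n-1)$. For the remaining values of $\delta$ the best constant is a step function and is attained by traces (Corollary \ref{all delta}).

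From \cite{oai}, \cite{br26} we take the idea of realizing such relations by maps between vector bundles while preventing Murray--von Neumann comparison by a characteristic class. Obstructions of this kind go back to Villadsen \cite{vil}, and products of $C^*$-algebras were proposed as a source of non-linear quasitraces in \cite{mr}. Our proof does not use the theorem of \cite{oai}. It owes its sharpness to two observations:
\begin{itemize}
\item[1)] One pair of bundles is enough. The infinite chain of bundles built in \cite[Prop. 2.3]{br26} can be replaced by a state on $K_0$ and comparison in an $AW^*$-factor.
\item[2)] The best base space is the space of \emph{all} solutions of $\sum x_i^*x_i=1_a$, $\sum x_ix_i^*=\frac ac1_c$ in $c\times a$ matrices, taken modulo unitary equivalence. For coprime $a$ and $c$ it is a closed manifold, and Schur's lemma shows that the relevant Euler number is odd.
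\end{itemize}
The space in 2) is a moduli space of representations of the Kronecker quiver with $n$ arrows, in the description of King \cite{king}. Our count of zeros is a unitary version of the well-known presentation of the diagonal of a fine moduli space as a degeneracy locus \cite{es}, \cite{kw}. We prove everything that we need about these spaces directly, by linear algebra and calculus.

Here is the plan of the text. Section \ref{preliminaries} collects the published results on quasitraces that we use, and introduces the admissible matrix sizes $(a,c)$, which we call roots. In Section \ref{manifold section} we attach to each root $\al$ a non-empty compact manifold $Z_\al$, and in Section \ref{borsuk section} we prove the Borsuk--Ulam theorem for it. Section \ref{comparison section} translates this into an exact criterion for Murray--von Neumann comparison (Theorem \ref{comparison theorem}) and derives the sharp inequality for quasitraces. The algebras $\B(n,\delta)$ are treated in Section \ref{application section}.

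\begin{notation}
An integer $n\geq2$ is fixed throughout, and unmarked sums run over $i=1,\dots,n$. We write $M_{c,a}$ for the complex $c\times a$ matrices, $M_a=M_{a,a}$, and $1_a$ for the unit of $M_a$. The trace $\tr$ is unnormalized, $\langle x,y\rangle=\tr(x^*y)$ and $\|x\|_2^2=\langle x,x\rangle$. For a tuple $x=(x_1,\dots,x_n)$ an expression such as $gxf$ means $(gx_1f,\dots,gx_nf)$. The Murray--von Neumann semigroup $V(A)$ of a $C^*$-algebra $A$ is ordered by subequivalence, and $K_0(A)^+$ is its image in $K_0(A)$.
\end{notation}

\section{Preliminaries on quasitraces and roots}\label{preliminaries}

By a \emph{quasitrace} on a unital $C^*$-algebra $A$ we mean a normalized $2$-quasitrace. This is a function $\tau:A\to\C$ with $\tau(1)=1$ which satisfies $\tau(x^*x)=\tau(xx^*)\geq0$, satisfies $\tau(h+ik)=\tau(h)+i\tau(k)$ for self-adjoint $h,k$, is linear on commutative $C^*$-subalgebras, and has an extension to $M_2(A)$ with the last three properties. A quasitrace extends to all matrix algebras over $A$ and defines an additive map $V(A)\to[0,\infty)$. The set $QT(A)$ of quasitraces is convex and compact in the topology of pointwise convergence. Each $\tau\in QT(A)$ descends to the quotient of $A$ by the closed ideal $\{x:\tau(x^*x)=0\}$. For all this see \cite{bh} or \cite[Sect. 1]{br26}.

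We shall use the following standard facts, cf. \cite{ber}, \cite{bh}, \cite[Sect. 1.3]{br26}.

\begin{theorem}\label{AW facts}
A finite $AW^*$-factor $\M$ is simple and has a unique quasitrace $\tau_\M$. Two projections in $\M$ are equivalent if and only if they have the same quasitrace. Matrix algebras over $\M$ and their non-zero corners are finite $AW^*$-factors. Either $\M$ is a matrix algebra, or it is of type $\mathrm{II}_1$ and $\tau_\M$ takes every value in $[0,1]$ on projections.
\end{theorem}

\begin{theorem}\label{quasitrace facts}
Let $A$ be a non-zero unital $C^*$-algebra.
\begin{itemize}
\item[i)] \emph{(\cite{han}, \cite{bh})} If $A$ is stably finite, then it has a quasitrace.
\item[ii)] \emph{(\cite[Thm. 3.3]{br92})} If $s:K_0(A)\to\R$ is additive, non-negative on $K_0(A)^+$ and $s([1])=1$, then there is $\tau\in QT(A)$ with $\tau(e)=s([e])$ for all projections $e\in A$.
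\item[iii)] \emph{(\cite{bh}, \cite[Sect. 4]{haa})} If $\tau$ is an extreme point of $QT(A)$, then there are a finite $AW^*$-factor $\M$ and a unital $^*$-homomorphism $\theta:A\to\M$ such that $\tau=\tau_\M\circ\theta$.
\end{itemize}
\end{theorem}

The next notion is that of \cite[Def. 1.15]{br26}, except that we allow $\delta>1$.

\begin{definition}
Let $\delta>0$. For projections $p$, $q$ in a $C^*$-algebra $A$ we write $p\precsim_{n,\delta}q$ if there are $x_1,\dots,x_n\in A$ such that
$$
\sum x_i^*x_i=p,\qquad \sum x_ix_i^*\leq\delta q .
$$
\end{definition}

In this situation $x_i\in qAp$, and the column with entries $x_i$ is a partial isometry. Hence
\begin{equation}\label{trivial comparison}
[p]\leq n[q]\qquad\text{in } V(A).
\end{equation}
The finer inequalities will be indexed by the following pairs of integers. The name refers to the root system of the Kronecker quiver \cite{kac}.

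\begin{definition}
A \emph{root} is a pair $\al=(a,c)$ of coprime positive integers such that
$$
a^2+c^2-nac\leq1 .
$$
With a root we always associate the integer $b:=na-c$.
\end{definition}

The defining inequality reads $bc\geq a^2-1$, so $b\geq0$. By symmetry $nc\geq a$. We put
$$
\delta_\pm:=\frac{n\pm\sqrt{n^2-4}}2,\qquad\qquad \nu_0:=0,\quad\nu_1:=1,\quad\nu_{k+2}:=n\nu_{k+1}-\nu_k .
$$
Thus $\delta_\pm$ are the zeros of $t^2-nt+1$, and $\delta_-\delta_+=1$.

\begin{lemma}\label{roots lemma}
\begin{itemize}
\item[i)] Coprime positive integers $a$, $c$ with $\delta_-\leq a/c\leq\delta_+$ form a root.
\item[ii)] For $k\geq1$ the pairs $(\nu_k,\nu_{k+1})$ and $(\nu_{k+1},\nu_k)$ are roots. The quotients $\nu_k/\nu_{k+1}$ increase strictly to $\delta_-$.
\item[iii)] For every $\delta\in[\delta_-,\delta_+]$ there are roots $(a_j,c_j)$ such that $a_j/c_j>\delta$, $a_j/c_j\to\delta$ and $a_j\to\infty$.
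\end{itemize}
\end{lemma}

\begin{proof}
i) For such a pair $a^2+c^2-nac\leq0$.

ii) By induction the sequence $(\nu_k)$ is strictly increasing and
$$
\nu_k^2+\nu_{k+1}^2-n\nu_k\nu_{k+1}=\nu_{k+1}^2-\nu_k\nu_{k+2}=1 .
$$
So consecutive terms are coprime and form roots, and $\nu_k/\nu_{k+1}$ increases strictly. Dividing by $\nu_{k+1}^2$ we see that the limit $t\leq1$ satisfies $t^2-nt+1=0$.

iii) If $\delta<\delta_+$, take distinct reduced fractions in $(\delta,\delta_+)$ tending to $\delta$. If $\delta=\delta_+$, take $(\nu_{j+1},\nu_j)$.
\end{proof}

\begin{example}\label{roots example}
The pair $(1,n-1)$ is a root with $b=1$. For every $a\geq1$ the pair $(a,(n-1)a+1)$ is a root with $b=a-1$, because $bc\geq(a-1)(a+1)$. We shall return to these roots below.
\end{example}

\section{The manifold $Z_\al$ of a root}\label{manifold section}

In this section and the next we fix a root $\al=(a,c)$.

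\begin{definition}
We put
$$
Z_\al:=\Big\{x\in (M_{c,a})^n:\ \sum x_i^*x_i=1_a,\quad \sum x_ix_i^*=\frac ac\,1_c\Big\}.
$$
The group $G:=U(a)\times U(c)$ acts on this compact set by $(u,v)\cdot x:=vxu^*$.
\end{definition}

The three statements of this section are known in the theory of quiver moduli and of operator scaling, cf. \cite{kac}, \cite{king}, \cite{gur}. We give direct proofs.

\begin{proposition}\label{nonempty}
The set $Z_\al$ is not empty.
\end{proposition}

\begin{proof}
The tuples satisfying $\sum x_i^*x_i=1_a$ form the Stiefel manifold of isometries $\C^a\to\C^{nc}$, which is compact and non-empty. Put $h(x):=\sum x_ix_i^*$, let $x$ minimize $\tr h(x)^2$ on this manifold, and write $h=h(x)$. Since $\tr h=a$, it is enough to show that $h$ is scalar.

The derivative of $\tr h(\cdot)^2$ at $x$ in the direction $y$ is $4\re\sum\langle y_i,hx_i\rangle$. By the method of Lagrange multipliers there is a self-adjoint $\Lambda\in M_a$ with $hx_i=x_i\Lambda$ for all $i$. For $\lambda\in\R$ let $e_\lambda$ and $f_\lambda$ be the projections onto $\ker(\Lambda-\lambda)$ and $\ker(h-\lambda)$. Then $f_\lambda x_i=x_ie_\lambda$, and so
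\begin{equation}\label{ranks}
\rank e_\lambda=\sum\tr(x_ie_\lambda x_i^*)=\tr(f_\lambda h)=\lambda\rank f_\lambda .
\end{equation}
Suppose that $h$ is not scalar. Then it has eigenvalues $\mu<a/c<\lambda$. Let $s,t,s',t'$ be the ranks of $e_\lambda,f_\lambda,e_\mu,f_\mu$, respectively. By \eqref{ranks} we have $\mu=s'/t'$ and $1/\lambda=t/s$, where $1\leq t'\leq c$ and $1\leq s\leq a$. Therefore
$$
\frac ac-\mu\geq\frac1{ct'}\geq\frac1{c^2},\qquad \frac ca-\frac1\lambda\geq\frac1{as}\geq\frac1{a^2}.
$$
Since $\al$ is a root, $n-a/c-c/a\geq-1/(ac)$, and we obtain
$$
\frac{nst'-ss'-tt'}{st'}=n-\mu-\frac1\lambda\geq-\frac1{ac}+\frac1{a^2}+\frac1{c^2}>0 .
$$
The tuples $y$ with $y_i\in f_\mu M_{c,a}e_\lambda$ form a complex vector space of dimension $nst'$. For such $y$ the sums $\sum x_i^*y_i$ and $\sum y_ix_i^*$ lie in $e_\mu M_ae_\lambda$ and $f_\mu M_cf_\lambda$, which have dimensions $ss'$ and $tt'$. Hence there is $y\neq0$ for which both sums vanish.

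Put $d:=\sum y_i^*y_i\in e_\lambda M_ae_\lambda$. For real $\varepsilon$ the tuple $x(\varepsilon):=(x+\varepsilon y)(1+\varepsilon^2d)^{-1/2}$ lies in the Stiefel manifold, and
$$
h(x(\varepsilon))=h+\varepsilon^2\Big(\sum y_iy_i^*-\sum x_idx_i^*\Big)+O(\varepsilon^3).
$$
As $hy_i=\mu y_i$ and $hx_id=\lambda x_id$, this gives
$$
\tr h(x(\varepsilon))^2=\tr h^2+2\varepsilon^2(\mu-\lambda)\tr d+O(\varepsilon^3).
$$
Since $\tr d>0$, this contradicts the choice of $x$.
\end{proof}

\begin{lemma}[Schur's lemma]\label{schur}
Let $x,z\in Z_\al$, and let $f\in M_a$, $g\in M_c$ satisfy $xf=gz$.
\begin{itemize}
\item[i)] There is $t\geq0$ such that $f^*f=t1_a$ and $g^*g=t1_c$.
\item[ii)] If $x=z$, then there is $\lambda\in\C$ such that $f=\lambda1_a$ and $g=\lambda1_c$.
\end{itemize}
\end{lemma}

\begin{proof}
We first prove ii) for self-adjoint $f$ and $g$. Let $\lambda$ be an eigenvalue of $f$, and let $e$, $e'$ be the projections onto $\ker(f-\lambda)$, $\ker(g-\lambda)$. Then $z_ie=e'z_i$, so
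$$
\rank e=\sum\tr(z_iez_i^*)=\frac ac\rank e'.
$$
Since $e\neq0$ and $a$, $c$ are coprime, this forces $e=1_a$ and $e'=1_c$.

In general, the relations defining $Z_\al$ give
\begin{align*}
\sum\|x_if-gz_i\|_2^2&=\|f\|_2^2+\frac ac\|g\|_2^2-2\re\sum\tr(z_i^*g^*x_if)\\
&=\sum\|fz_i^*-x_i^*g\|_2^2 .
\end{align*}
Thus $xf=gz$ implies $zf^*=g^*x$. Consequently $zf^*f=g^*xf=g^*gz$, and i) follows from the self-adjoint case. If $x=z$, then $zf=gz$ and $zf^*=g^*z$. The self-adjoint case now applies to the real parts and to the imaginary parts of $f$ and $g$, which proves ii).
\end{proof}

\begin{proposition}\label{manifold}
The set $Z_\al$ is a smooth submanifold of $(M_{c,a})^n$ of real dimension $2nac-a^2-c^2+1$. If $y$ is tangent to $Z_\al$ at $z$, then
\begin{equation}\label{normal directions}
\re\sum\langle y_i,\,gz_i-z_if\rangle=0\qquad\text{for all self-adjoint } f\in M_a,\ g\in M_c.
\end{equation}
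\end{proposition}

\begin{proof}
The map $\Phi(x):=(\sum x_i^*x_i,\sum x_ix_i^*)$ takes values in the real vector space $W$ of pairs of self-adjoint matrices with equal traces, and $\dim W=a^2+c^2-1$. Every linear functional on $W$ has the form $\ell(f',g')=\tr(gg')-\tr(ff')$ with self-adjoint $f$, $g$. For $z\in Z_\al$ and any tuple $y$ we have
$$
\ell(d\Phi_z(y))=2\re\sum\langle y_i,\,gz_i-z_if\rangle .
$$
If this vanishes for all $y$, then $zf=gz$. By Lemma \ref{schur} ii), $f$ and $g$ are then the same scalar, so $\ell=0$ on $W$. Hence $d\Phi_z$ is onto. Thus $Z_\al$ is a regular level set of $\Phi$ with tangent space $\ker d\Phi_z$, and both assertions follow.
\end{proof}

For $z\in Z_\al$ the row $\sqrt{c/a}\,(z_1,\dots,z_n)$ is a coisometry $\C^{na}\to\C^c$. Its kernel has dimension $b$.

\begin{definition}
A \emph{complement} of $z\in Z_\al$ is a tuple $w\in(M_{a,b})^n$ such that the column with entries $w_i$ is an isometry of $\C^b$ onto this kernel.
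\end{definition}

The projections onto the kernel and onto its orthogonal complement add up to the identity. In terms of entries,
\begin{equation}\label{complement identity}
w_iw_j^*+\frac ca\,z_i^*z_j=\begin{cases}1_a,& i=j,\\ 0,& i\neq j.\end{cases}
\end{equation}
A linear map vanishes on the kernel of the row exactly when it factors through the row. So for $y\in(M_{c,a})^n$ we have
\begin{equation}\label{complement kernel}
\sum y_iw_i=0\quad\Longleftrightarrow\quad y=gz\ \text{ for some } g\in M_c .
\end{equation}

\section{Borsuk--Ulam theorem for $Z_\al$}\label{borsuk section}

The only topological obstruction that we need is the Euler number modulo $2$.

\begin{lemma}\label{parity}
Let $\xi$ be a smooth real vector bundle of rank $N$ over a closed smooth manifold $Y$ of dimension $N$. If $\xi$ has a smooth section which is transverse to the zero section and has exactly one zero, then every continuous section of $\xi$ has a zero.
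\end{lemma}

\begin{proof}
A continuous section without zeros can be uniformly approximated by a smooth one without zeros. Any two smooth sections are homotopic as maps from $Y$ to the total space. Their intersection numbers modulo $2$ with the zero section therefore agree \cite[Ch. 2, \S4]{gp}, whereas here they would be $0$ and $1$.
\end{proof}

Let $S:=\{f\in M_a:\|f\|_2^2=a\}$. We let $G$ act on $Z_\al\times S$ and on $M_{c,b}$ by
$$
(u,v)\cdot(x,f):=(vxu^*,uf),\qquad (u,v)\cdot m:=vm .
$$

\begin{theorem}[Borsuk--Ulam theorem for $Z_\al$]\label{borsuk ulam}
Every continuous $G$-equivariant map $Z_\al\times S\to M_{c,b}$ has a zero.
\end{theorem}

\begin{proof}
The action on $Z_\al\times S$ is free. Indeed, if $vxu^*=x$, then $u$ and $v$ are the same scalar by Lemma \ref{schur} ii), and $uf=f$ forces this scalar to be $1$. By Proposition \ref{manifold}, the quotient $Y:=(Z_\al\times S)/G$ is thus a closed smooth manifold of dimension
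$$
(2nac-a^2-c^2+1)+(2a^2-1)-(a^2+c^2)=2c(na-c)=2cb .
$$
Equivariant maps $Z_\al\times S\to M_{c,b}$ are the same as sections of the associated vector bundle $\xi:=(Z_\al\times S\times M_{c,b})/G$ over $Y$, whose real rank is also $2cb$. So it suffices to produce a section as in Lemma \ref{parity}.

Using Proposition \ref{nonempty}, fix $z\in Z_\al$ and a complement $w$ of $z$. The map
$$
\sigma(x,f):=\sum x_ifw_i
$$
is smooth and equivariant, and $\sigma(z,1_a)=0$. Suppose that $\sigma(x,f)=0$. By \eqref{complement kernel} there is $g\in M_c$ with $xf=gz$. Since $\|f\|_2^2=a$, Lemma \ref{schur} i) shows that $f$ and $g$ are unitary. Hence $(x,f)=(f,g)\cdot(z,1_a)$. Thus the zeros of $\sigma$ form a single orbit, and the corresponding section of $\xi$ has exactly one zero.

It remains to check transversality. A tangent vector to $Z_\al\times S$ at $(z,1_a)$ is a pair $(y,f)$, where $y$ is tangent to $Z_\al$ at $z$ and $\re\tr f=0$. The vectors tangent to the orbit are the pairs
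\begin{equation}\label{orbit directions}
(g'z-zf',\,f'),\qquad f'\in M_a,\ g'\in M_c\ \text{ skew-adjoint}.
\end{equation}
The derivative of $\sigma$ at $(z,1_a)$ sends $(y,f)$ to $\sum(y_i+z_if)w_i$. If this is zero, then $y=gz-zf$ for some $g\in M_c$, by \eqref{complement kernel}. We claim that $(y,f)$ is tangent to the orbit. After subtracting the vector \eqref{orbit directions} given by the skew-adjoint parts of $f$ and $g$, we may assume that $f$ and $g$ are self-adjoint. Then \eqref{normal directions} says that $\sum\|y_i\|_2^2=0$. So $zf=gz$, and $f$ is a real scalar by Lemma \ref{schur} ii). As $\re\tr f=0$, we get $f=0$, which proves the claim.

The derivative of $\sigma$ therefore induces an injective map from the tangent space of $Y$ at the zero into $M_{c,b}$. The two dimensions agree, so this map is bijective and the section is transverse.
\end{proof}

\begin{example}
For the root $(1,n-1)$ a point of $Z_\al$ is, up to a fixed scalar, a coisometry $\C^n\to\C^{n-1}$. Passing to its kernel identifies $Y$ with the projective space $\C P^{n-1}$ and $\xi$ with the tautological quotient bundle. The section $\sigma$ is the image of a fixed non-zero vector of $\C^n$, and it vanishes only at the line spanned by that vector.
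\end{example}

\section{Comparison Theorem for the relation $\precsim_{n,\delta}$}\label{comparison section}

We now turn $Z_\al$ into a $C^*$-algebra.

\begin{definition}
For a root $\al=(a,c)$ we let $D_\al$ be the unital $C^*$-algebra of continuous functions $F:Z_\al\to M_{a+c}$ such that
$$
F(vxu^*)=(u\oplus v)F(x)(u\oplus v)^*,\qquad (u,v)\in G,\ x\in Z_\al .
$$
It contains the constant projections $p_\al:=1_a\oplus0$ and $q_\al:=0\oplus1_c$, and the functions
$$
X_{\al,i}(x):=\begin{pmatrix}0&0\\ x_i&0\end{pmatrix},\qquad i=1,\dots,n.
$$
\end{definition}

By the definition of $Z_\al$ we have
\begin{equation}\label{relations in D}
p_\al+q_\al=1,\qquad \sum X_{\al,i}^*X_{\al,i}=p_\al,\qquad \sum X_{\al,i}X_{\al,i}^*=\frac ac\,q_\al .
\end{equation}

\begin{theorem}[Comparison Theorem]\label{comparison theorem}
Let $\al=(a,c)$ be a root and $b=na-c$.
\begin{itemize}
\item[i)] If $p\precsim_{n,\delta}q$ in a $C^*$-algebra $A$ and $\delta<a/c$, then $a[p]\leq b[q]$ in $V(A)$.
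\item[ii)] The inequality $a[p_\al]\leq b[q_\al]$ fails in $V(D_\al)$.
\end{itemize}
In particular, $p\precsim_{n,\delta}q$ implies $a[p]\leq b[q]$ in all $C^*$-algebras if and only if $\delta<a/c$.
\end{theorem}

\begin{proof}
i) Let $x_1,\dots,x_n\in qAp$ witness the relation. Choose $z\in Z_\al$ with a complement $w$, and put
$$
R:=\sum z_i\otimes x_i\in M_{c,a}(qAp),\qquad T:=\sum w_i^*\otimes x_i\in M_{b,a}(qAp).
$$
By \eqref{complement identity} we have $T^*T+\frac caR^*R=1_a\otimes p$. Writing $R=\sum(1_c\otimes x_i)(z_i\otimes p)$ as a row times a column we get
$$
\|R\|^2\leq\Big\|\sum x_ix_i^*\Big\|\,\Big\|\sum z_i^*z_i\Big\|\leq\delta .
$$
Hence $T^*T\geq(1-\delta c/a)(1_a\otimes p)$, so $T^*T$ is invertible in $M_a(pAp)$. Thus $T(T^*T)^{-1/2}$ is a partial isometry with source projection $1_a\otimes p$ and range projection under $1_b\otimes q$.

ii) Suppose that there is $T=(T_{jk})\in M_{b,a}(q_\al D_\al p_\al)$ with $T^*T=1_a\otimes p_\al$. Each entry is a continuous function $T_{jk}:Z_\al\to M_{c,a}$ satisfying $T_{jk}(vxu^*)=vT_{jk}(x)u^*$. For $x\in Z_\al$ and $f\in S$ with columns $f_1,\dots,f_a$, let $\sigma'(x,f)\in M_{c,b}$ be the matrix whose $j$-th column is $\sum_{k=1}^aT_{jk}(x)f_k$. Then $\sigma'$ is continuous and equivariant, and $\|\sigma'(x,f)\|_2=\|f\|_2\neq0$. This contradicts Theorem \ref{borsuk ulam}.

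The last assertion follows from i), ii) and \eqref{relations in D}.
\end{proof}

\subsection{The sharp inequality for quasitraces}
Each algebra $D_\al$ is nuclear, so its quasitraces are traces and do not detect item ii) above. The failure of comparison becomes visible when $a$ tends to infinity.

\begin{proposition}\label{limit quasitrace}
Let $\delta\in[\delta_-,\delta_+]$, and let $\al_j=(a_j,c_j)$ be roots with $a_j\to\infty$ and $a_j/c_j\to\delta$. Let $p$, $q$, $x_i$ be the images of the sequences $(p_{\al_j})_j$, $(q_{\al_j})_j$, $(X_{\al_j,i})_j$ in
$$
D:=\prod_jD_{\al_j}\Big/\bigoplus_jD_{\al_j}.
$$
Then $p+q=1$, $\sum x_i^*x_i=p$ and $\sum x_ix_i^*=\delta q$. Moreover, there is $\tau\in QT(D)$ with $\tau(p)\geq(n-1/\delta)\tau(q)$.
\end{proposition}

\begin{proof}
The relations follow from \eqref{relations in D}. Put $r:=n-1/\delta$ and $b_j:=na_j-c_j$. Then $r\geq\delta_->0$ and $b_j/a_j\to r$. We first show that for integers $k\geq1$, $l\geq0$,
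\begin{equation}\label{in V}
k[p]\leq l[q]\ \text{ in } V(D)\quad\Longrightarrow\quad l/k\geq r .
\end{equation}
Let $T\in M_{l,k}(qDp)$ satisfy $T^*T=1_k\otimes p$, and lift it to a sequence of elements $T_j\in M_{l,k}(q_{\al_j}D_{\al_j}p_{\al_j})$. For large $j$ we have $\|T_j^*T_j-1_k\otimes p_{\al_j}\|<1$, and so $k[p_{\al_j}]\leq l[q_{\al_j}]$. With $m_j:=\lceil a_j/k\rceil$ this gives $a_j[p_{\al_j}]\leq m_jl[q_{\al_j}]$. By Theorem \ref{comparison theorem} ii) we must have $m_jl>b_j$. Dividing by $a_j$ and letting $j\to\infty$ we obtain \eqref{in V}.

Next we show that for integers $k\geq1$ and $l\in\Z$,
\begin{equation}\label{in K}
l[q]-k[p]\in K_0(D)^+\quad\Longrightarrow\quad l/k\geq r .
\end{equation}
Put $l':=\max\{l,0\}$. There is $e\in V(D)$ with $k[p]+e\leq l'[q]+e$ in $V(D)$. By \eqref{trivial comparison} we have $[1]\leq(n+1)[q]$, so $e\leq N[q]$ for some $N$. Induction on $m$ gives
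$$
mk[p]+e\leq ml'[q]+e\leq(ml'+N)[q],\qquad m\geq1 .
$$
By \eqref{in V}, $(ml'+N)/(mk)\geq r$ for all $m$. Hence $l'/k\geq r>0$. In particular $l'=l$, and \eqref{in K} holds.

We finish with the Hahn--Banach argument of Goodearl and Handelman \cite{gh}. For $\gamma\in K_0(D)$ put
$$
\rho(\gamma):=\inf\big\{l/k:\ k\geq1,\ l\in\Z,\ l[q]-k\gamma\in K_0(D)^+\big\}.
$$
Since $[q]$ is an order unit, $\rho<\infty$. The function $\rho$ is subadditive and satisfies $\rho(m\gamma)=m\rho(\gamma)$ for $m\geq1$. By \eqref{in K}, $r\leq\rho([p])\leq\rho(\gamma)+\rho([p]-\gamma)$, so $\rho$ is real valued. It therefore induces a sublinear function on $K_0(D)\otimes\Q$, and there is an additive map $s:K_0(D)\to\R$ with $s\leq\rho$ and $s([p])=\rho([p])\geq r$.

For $\gamma\in K_0(D)^+$ we have $\rho(-\gamma)\leq0$, so $s(\gamma)\geq0$. From $\rho(\pm[q])\leq\pm1$ we get $s([q])=1$. Now apply Theorem \ref{quasitrace facts} ii) to $s/s([1])$.
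\end{proof}

\begin{theorem}[Sharp inequality for quasitraces]\label{sharp inequality}
Let $\delta_-\leq\delta\leq\delta_+$.
\begin{itemize}
\item[i)] If $p\precsim_{n,\delta}q$ in a unital $C^*$-algebra $A$, then $\tau(p)\leq(n-1/\delta)\tau(q)$ for all $\tau\in QT(A)$.
\item[ii)] There are a finite $AW^*$-factor $\M$, projections $p,q\in\M$ with $p+q=1$, and $x_1,\dots,x_n\in\M$ such that
$$
\sum x_i^*x_i=p,\qquad\sum x_ix_i^*=\delta q,\qquad \tau_\M(p)=\Big(n-\frac1\delta\Big)\tau_\M(q).
$$
\end{itemize}
If $\delta_-<\delta<\delta_+$, then the factor in ii) has no tracial state and is of type $\mathrm{II}_1$.
\end{theorem}

\begin{proof}
Let $(a_j,c_j)$ be roots as in Lemma \ref{roots lemma} iii).

i) Theorem \ref{comparison theorem} i) gives $\tau(p)\leq(n-c_j/a_j)\tau(q)$. Let $j\to\infty$.

ii) Form $D$ as in Proposition \ref{limit quasitrace}. By that proposition and i), the continuous affine function $\tau\mapsto\tau(p)-(n-1/\delta)\tau(q)$ on $QT(D)$ has maximum $0$. By the Krein--Milman theorem the maximum is attained at an extreme point. Apply Theorem \ref{quasitrace facts} iii) to this point and take the images of $p$, $q$ and the $x_i$.

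A tracial state on $\M$ would coincide with $\tau_\M$, and so $\tau_\M(p)=\delta\tau_\M(q)$. Since $\tau_\M(q)\neq0$, this would give $\delta=n-1/\delta$, that is $\delta=\delta_\pm$. Hence for $\delta_-<\delta<\delta_+$ there is no tracial state, and $\M$ is not a matrix algebra.
\end{proof}

We can now describe the best constant for every $\delta>0$. Let $\kappa_n(\delta)$ be the least $\kappa\geq0$ such that $\tau(p)\leq\kappa\,\tau(q)$ whenever $p\precsim_{n,\delta}q$ in a unital $C^*$-algebra $A$ and $\tau\in QT(A)$.

\begin{corollary}\label{all delta}
With $k=0,1,2,\dots$ and the convention $\nu_1/\nu_0=\infty$ we have
$$
\kappa_n(\delta)=\begin{cases}
\nu_k/\nu_{k+1}, &\text{if }\ \nu_k/\nu_{k+1}\leq\delta<\nu_{k+1}/\nu_{k+2},\\[2pt]
n-1/\delta, &\text{if }\ \delta_-\leq\delta\leq\delta_+,\\[2pt]
\nu_{k+2}/\nu_{k+1}, &\text{if }\ \nu_{k+2}/\nu_{k+1}\leq\delta<\nu_{k+1}/\nu_k .
\end{cases}
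$$
In particular, the inequality $\tau(p)\leq\delta\,\tau(q)$, which holds for traces, holds for all quasitraces if and only if $\delta+1/\delta\geq n$.
\end{corollary}

\begin{proof}
The listed intervals cover $(0,\infty)$ by Lemma \ref{roots lemma} ii), and the middle line is Theorem \ref{sharp inequality}.

The upper bound in the first line is Theorem \ref{comparison theorem} i) for the root $(\nu_{k+1},\nu_{k+2})$, for which $b=\nu_k$. In the third line it is \eqref{trivial comparison} if $k=0$. If $k\geq1$, it comes from the root $(\nu_{k+1},\nu_k)$, for which $b=\nu_{k+2}$.

If $\al=(a,c)$ is a root with $a/c\leq\delta$, then a point of $Z_\al$ and the trace of $M_{a+c}$ show that $\kappa_n(\delta)\geq a/c$. This gives the lower bounds, the case $k=0$ of the first line being trivial. The last assertion is read off from the formula.
\end{proof}

\begin{example}
Take the roots $(a,(n-1)a+1)$, $a\geq1$, of Example \ref{roots example}. Let $A$ be the $C^*$-subalgebra of the product of the corresponding algebras $D_\al$ generated by the unit and the $n$ sequences $(X_{\al,i})_\al$, and let $p=(p_\al)_\al\in A$. The algebra $A$ is finitely generated and residually finite dimensional. By \eqref{relations in D}, every tracial state on $A$ satisfies $\tau(p)\leq1/n$. By Proposition \ref{limit quasitrace} and Theorem \ref{sharp inequality} i), the maximum of $\tau(p)$ over $QT(A)$ is $1/2$. So for $n\geq3$ there is a state on $K_0(A)$ which is not induced by any trace.
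\end{example}

\section{Application to the algebras $\B(n,\delta)$}\label{application section}

To pass from two projections to the relations \eqref{haagerup relations} we only have to make $p$ and $q$ equivalent.

\begin{theorem}[Range of Haagerup's relations]\label{main theorem}
Let $n\geq2$ and $1/n\leq\delta<1$. Then each of the statements below implies all the others:
\begin{itemize}
\item[i)] $\delta\geq1/(n-1)$;
\item[ii)] some $AW^*$-factor of type $\mathrm{II}_1$ contains elements $x_1,\dots,x_n$ with $\sum x_i^*x_i=1$ and $\sum x_ix_i^*=\delta\cdot1$;
\item[iii)] some separable, simple, unital, stably finite $C^*$-algebra contains an $(n,\delta)$-hyponormal tuple;
\item[iv)] $\B(n,\delta)$ has a quasitrace;
\item[v)] $\B(n,\delta)$ is not properly infinite.
\end{itemize}
\end{theorem}

\begin{proof}
i) $\Rightarrow$ ii). As $\delta<1$, we have $n\geq3$. The polynomial $t^2-nt+1$ is then negative at $t=1/(n-1)$ and at $t=1$, so $\delta_-<\delta<\delta_+$. A unital algebra containing a tuple as in ii) has no tracial state. By Theorem \ref{AW facts} it is therefore enough to find such a tuple in some finite $AW^*$-factor.

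Suppose first that $\delta=a/c$ in lowest terms. Then $\al=(a,c)$ is a root and $a<c$. Let $\M$, $p$, $q$, $x_i$ be as in Theorem \ref{sharp inequality} ii). Since $n-1/\delta\geq1$, we have $\tau_\M(p)\geq\tau_\M(q)$. As $\M$ is of type $\mathrm{II}_1$, it contains a projection $e$ with
$$
(c-a)\,\tau_\M(e)=\tau_\M(p)-\tau_\M(q).
$$
(In the extreme case $\delta=1/(n-1)$ one has $e=0$.) Choose $z\in Z_\al$, and regard $z_i$ and $1_a$ as $c\times c$ matrices by adding zeros. In the finite $AW^*$-factor $M_{1+c}(\M)$ put
$$
y_i:=x_i\oplus(z_i\otimes e),\qquad P:=p\oplus(1_a\otimes e),\qquad Q:=q\oplus(1_c\otimes e).
$$
Then $\sum y_i^*y_i=P$ and $\sum y_iy_i^*=\delta Q$. By the choice of $e$, the projections $P$ and $Q$ have the same non-zero quasitrace. So there is $v$ with $v^*v=Q$ and $vv^*=P$. The elements $vy_i$ satisfy the required relations in the finite $AW^*$-factor $PM_{1+c}(\M)P$.

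If $\delta$ is irrational, choose rational numbers $\delta_j\in[1/(n-1),1)$ tending to $\delta$, and finite $AW^*$-factors $\M_j$ containing the corresponding tuples. The limit of the $\tau_{\M_j}$ along a free ultrafilter is a quasitrace $\tau$ on $\prod_j\M_j$. The ideal $\{x:\tau(x^*x)=0\}$ contains $\bigoplus_j\M_j$. The quotient by this ideal thus has a quasitrace and contains a tuple with $\sum x_i^*x_i=1$, $\sum x_ix_i^*=\delta\cdot1$. Now apply Theorem \ref{quasitrace facts} iii) to any extreme quasitrace of the quotient.

ii) $\Rightarrow$ iii). By Theorem \ref{AW facts} the factor is simple and stably finite. A countable subset of a simple $C^*$-algebra is contained in a separable simple $C^*$-subalgebra \cite[II.8.5]{bla}. Apply this to $\{1,x_1,\dots,x_n\}$.

iii) $\Rightarrow$ iv). The algebra in iii) has a quasitrace by Theorem \ref{quasitrace facts} i), and $\B(n,\delta)$ maps unitally into it.

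iv) $\Rightarrow$ v). A quasitrace excludes the inequality $2[1]\leq[1]$.

v) $\Rightarrow$ i). Suppose that $\delta<1/(n-1)$. A unital $C^*$-algebra is properly infinite if all its non-zero quotients are infinite \cite[Cor. 3.15]{kr}. So by v) there is a non-zero finite quotient of $\B(n,\delta)$. Let $x_1,\dots,x_n$ be the images of the generators there.

For a unitary matrix $(\lambda_{ij})\in M_n$ the elements $y_i:=\sum_j\lambda_{ij}x_j$ again satisfy \eqref{haagerup relations}. In particular $\|y_i\|^2\leq\delta$, whence
$$
y_1^*y_1=1-\sum_{i=2}^ny_i^*y_i\geq1-(n-1)\delta>0 .
$$
Thus every non-trivial linear combination of the $x_j$ is left invertible. By finiteness it is invertible. Then $x_2^{-1}x_1-\lambda=x_2^{-1}(x_1-\lambda x_2)$ is invertible for all $\lambda\in\C$, which is impossible since spectra are non-empty.
\end{proof}

\begin{corollary}
The least $n$ such that some $\B(n,\delta)$ with $\delta<1$ has a quasitrace is $n=3$. For $1/3\leq\delta<1$ the algebra $\B(3,\delta)$ has a quasitrace if $\delta\geq1/2$, and it is properly infinite otherwise.
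\end{corollary}

\begin{corollary}
Let $\delta>0$. The equations $\sum x_i^*x_i=1$, $\sum x_ix_i^*=\delta\cdot1$ have a solution in some non-zero stably finite unital $C^*$-algebra if and only if
$$
\frac1{n-1}\leq\delta\leq n-1 .
$$
\end{corollary}

\begin{proof}
For $\delta<1/n$ there is no solution in any non-zero $C^*$-algebra, and for $1/n\leq\delta<1$ the assertion follows from Theorem \ref{main theorem} and Theorem \ref{quasitrace facts} i). For $\delta=1$ there are scalar solutions. The substitution $x_i\mapsto\delta^{-1/2}x_i^*$ exchanges $\delta$ and $1/\delta$.
\end{proof}

\end{document}
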